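\documentclass[12pt]{amsart}

\usepackage{amssymb, hyperref, fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ent}{\mathbf{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Sur}{\mathrm{Sur}}
\newcommand{\Aut}{\mathrm{Aut}}

\title[Random subgraphs of vertex-transitive graphs]{Singularity and sandpile groups of random subgraphs of vertex-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a connected vertex-transitive graph of degree $d$ on $n$ vertices, and let $\Gamma_p$ be obtained by keeping each edge independently with probability $p\leq 1/2$. We show that the adjacency matrix of $\Gamma_p$ is nonsingular with probability $1-o(1)$ when $pd\geq C\log n$, where $C$ is an absolute constant. This range is optimal up to the value of $C$. In particular, symmetric periodic Bernoulli band matrices of bandwidth $C\log n$ are nonsingular with high probability. If $pd/\log n\to\infty$, we also show that the Sylow subgroups of the sandpile group of $\Gamma_p$ follow the law found by Wood for the complete graph, at all odd primes, and at the prime two if $\Gamma$ is non-bipartite.
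\end{abstract}

\maketitle

\section{Introduction}

Throughout this article, $\Gamma=(V,E)$ stands for a connected, simple, $d$-regular graph with $n\geq 2$ vertices. The random spanning subgraph containing each edge of $\Gamma$ independently with probability $p$ is written as $\Gamma_p$. The \emph{sandpile group} $S(\Gamma_p)$ is the quotient of the lattice of zero-sum vectors in $\bbZ^V$ by the image of the Laplacian of $\Gamma_p$. When $\Gamma_p$ is connected, the order of this group is the number of spanning trees of $\Gamma_p$.

Koml\'os \cite{Komlos} proved that a large square matrix with independent Bernoulli entries is nonsingular with high probability. The corresponding statement for symmetric matrices was established by Costello, Tao and Vu \cite{CTV}. Costello and Vu \cite{CostelloVu} then showed that if $\Gamma$ is complete, the adjacency matrix of $\Gamma_p$ is nonsingular with high probability in the whole range
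$$
(1+\varepsilon)\frac{\log n}{n}\leq p\leq \frac12,
$$
and Addario-Berry and Eslava \cite{ABE} obtained the hitting time version. For the complete graph and fixed $p$, Wood \cite{Wood} determined the limiting law of the Sylow subgroups of $S(\Gamma_p)$, confirming a prediction made in \cite{CKLPW}. M\'esz\'aros \cite{MeszarosRegular} proved an analogue for random regular graphs.

Replacing the complete graph by a sparse graph $\Gamma$ forces most entries of the matrix to vanish, and much less is known in this situation. For matrices with independent entries, Rudelson and Zeitouni \cite{RZ} and Cook \cite{Cook} bounded the smallest singular value when the support is dense and well connected. Jain, Jana, Luh and O'Rourke \cite{JJLO} treated block band matrices of polynomial bandwidth. M\'esz\'aros \cite{MeszarosBand} proved that a non-symmetric band matrix of width $w$ with Haar distributed $\ell$-adic entries has a Cohen--Lenstra cokernel in the limit precisely when $w-\log_\ell n\to\infty$. Kang, Lee and Yu \cite{KLY} studied which other patterns of zeros lead to this law. On the combinatorial side, Cao, Lu and Zhao \cite{CLZ} recently obtained matchings and $2$-factors in random subgraphs of arbitrary connected vertex-transitive graphs.

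This leaves the problem of whether the theorems of Costello, Tao and Vu and of Wood hold on every connected vertex-transitive graph of sufficiently large degree. Such a graph may have very poor expansion, and it may be locally bipartite without being bipartite. We show that the answer is positive.

\begin{theorem}
\label{Thm:Main}
There is an absolute constant $C$ with the following property. If $\Gamma$ is vertex-transitive and $\rho=\min\{p,1-p\}$ satisfies $\rho d\geq C\log n$, then the adjacency matrix of $\Gamma_p$ is singular with probability at most $C(\rho d)^{-1/5}$.
\end{theorem}

The order $\log n$ is optimal for every $\Gamma$. Indeed, if $p\leq\frac12$ and $pd\leq\frac12\log n$, then the number of isolated vertices of $\Gamma_p$ has mean $\mu=n(1-p)^d\geq n^{0.3}$ and variance at most $\mu(1+dp(1-p)^{d-1})\leq 2\mu$. So the matrix has a zero row with high probability.

The proof allows other laws for the entries, such as random signs. Taking $\Gamma$ to be a power of a cycle, we get the following.

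\begin{corollary}
\label{Cor:Band}
Let $C\log n\leq w<n/2$, where $C$ is a large absolute constant. Consider the symmetric matrix indexed by $\bbZ/n\bbZ$ which has independent uniform signs at the pairs of cyclic distance $1,\ldots,w$, and zeros elsewhere. It is nonsingular with probability $1-O(w^{-1/5})$.
\end{corollary}

Our second result describes the sandpile group.

\begin{theorem}
\label{Thm:Sandpile}
Let $\ell$ be a prime and $K$ be a finite abelian $\ell$-group. Let $\Gamma$ run through a sequence of vertex-transitive graphs, which are non-bipartite if $\ell=2$. Suppose that $\min\{p,1-p\}\,d/\log n\to\infty$. Then the probability that $S(\Gamma_p)$ is finite with Sylow $\ell$-subgroup isomorphic to $K$ tends to
$$
\frac{\#\{\text{symmetric, bilinear, perfect pairings } K\times K\to\mathbb{C}^\times\}}{|K|\,|\Aut(K)|}\prod_{i\geq0}(1-\ell^{-2i-1}).
$$
\end{theorem}

For instance, if $\Gamma$ is non-bipartite, then $\Gamma_p$ has an odd number of spanning trees with limiting probability $0.419\ldots$. To our knowledge, neither theorem was known for general vertex-transitive graphs of degree $n^{1/2}$, even with $p=\frac12$.

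By Fourier inversion, both results reduce to an estimate for the partition function of a spin system on $\Gamma$. This estimate is Theorem \ref{Thm:Spin}, and symmetry enters its proof only through Lemma \ref{Lemma:Covering}. Theorem \ref{Thm:Main} and Corollary \ref{Cor:Band} are special cases of Theorem \ref{Thm:Rank}. Theorem \ref{Thm:Sandpile} is proved in Section \ref{Sec:Sandpile}.

\begin{remark}
All the results hold under Condition \ref{Cond} below, which also covers Cayley sum graphs and the twisted variants of Cayley and Cayley sum graphs. We do not determine the best constant in Theorem \ref{Thm:Main}. In particular, the theorem does not apply to the hypercube, whose degree is $\log_2 n$.
\end{remark}

\section{A covering lemma}

Put $\Gamma^+=\Gamma$ if $\Gamma$ is bipartite, and let $\Gamma^+$ be the bipartite double cover $\Gamma\times K_2$ otherwise. In both cases, $\Gamma^+$ is a connected, bipartite, $d$-regular graph covering $\Gamma$. Its two sides are denoted by $V_0,V_1$.

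\begin{condition}
\label{Cond}
The automorphisms of $\Gamma^+$ that preserve $V_0$ and $V_1$ act transitively on each of these two sets.
\end{condition}

This condition holds if there is a group of pairs $(g,h)$ of permutations of $V$, transitive in each coordinate, such that $u,v$ are adjacent exactly when $g(u),h(v)$ are. Indeed, such pairs act on $\Gamma\times K_2$, and $\Gamma^+$ is isomorphic to a component of this graph. For a vertex-transitive graph, we take $g=h$. Such pairs also exist for twisted Cayley graphs and twisted Cayley sum graphs, as noted in \cite[Section 3]{Saha}. If the neighbours of $x$ are the elements $\sigma(xs)$, for a group automorphism $\sigma$ and $s$ in a fixed set, one can use $(x,y)\mapsto(tx,\sigma(t)y)$. If they are the elements $\sigma(x^{-1}s)$, one can use $(x,y)\mapsto(xt,\sigma(t)^{-1}y)$.

We assume Condition \ref{Cond} in the rest of the article.

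\begin{lemma}
\label{Lemma:Covering}
There exist weights $w:E\to[0,1]$ whose sum over the edges at any vertex is $1$, a random nonempty connected subgraph $T$ of $\Gamma^+$ with at most $10n/d$ edges, and random paths $P_x$ from $x$ to $T$, one for each vertex $x$ of $\Gamma^+$, with the following property. For any $F\subseteq E$, the set $F^+$ of edges of $\Gamma^+$ lying over $F$ satisfies
\begin{equation}
\label{Eqn:Load}
d\,\bbE|E(T)\cap F^+|+\sum_x\bbP(P_x\text{ has an edge in }F^+)\leq 28\sum_{e\in F}w(e).
\end{equation}
\end{lemma}

\begin{proof}
Let $N\leq 2n$ be the number of vertices of $\Gamma^+$. Choose a maximal set $S$ of vertices at pairwise distance at least three. Their neighbourhoods are disjoint, so $|S|\leq N/d$. By maximality, each vertex $x$ is joined to $S$ by a path $P_x^0$ of length at most two. As $\Gamma^+$ is connected, the pairs of elements of $S$ at distance at most five form a connected graph on $S$. Replacing the edges of a spanning tree of this graph by shortest paths, we obtain a connected subgraph $T^0$ of $\Gamma^+$ which contains $S$ and has at most $5N/d$ edges.

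Let $g$ be a uniformly random side-preserving automorphism of $\Gamma^+$, and put $T=gT^0$ and $P_{gx}=gP^0_x$. The function
$$
e\mapsto d\,\bbP(e\in E(T))+\sum_x\bbP(e\in E(P_x))
$$
is invariant under these automorphisms, and its total is at most $7N$. By Condition \ref{Cond}, its sum over the edges at a vertex is the same for all vertices, and is at most $14$. Adding its values over the lifts of each edge of $\Gamma$, we get a function on $E$ whose vertex sums are all equal and at most $28$. Add a non-negative constant to this function to make the vertex sums equal to $28$, and divide by $28$. This gives $w$.
\end{proof}

\section{The partition function}

\subsection{Notations}

Let $\Omega$ be a set of $q$ elements with a symmetric relation $\sim$, called \emph{compatibility}, which holds for at least one pair. A \emph{pattern} is a pair $(L,W)$ of subsets of $\Omega$ such that $a\sim b$ for all $a\in L$, $b\in W$. Let $D$ be the largest value of $|L||W|$ over all patterns, and call a pattern \emph{dominant} if it attains this value. In a dominant pattern, each of the two sets consists of all the elements compatible with every element of the other.

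A \emph{configuration} is an element $s$ of $\Omega^V$. Let $e(s)$ be the number of edges $uv$ with $s_u\not\sim s_v$. If $\Gamma$ is bipartite, every dominant pattern $(L,W)$ is called \emph{admissible}, and its \emph{ground states} are the configurations with $s(V_0)\subseteq L$, $s(V_1)\subseteq W$. If $\Gamma$ is non-bipartite, the admissible patterns are the dominant patterns of the form $(L,L)$, and their ground states are the configurations with $s(V)\subseteq L$. Each admissible pattern has $D^{n/2}$ ground states, and $e(s)$ vanishes on them.

In this section, $c$ and $C$ denote positive constants which depend only on $(\Omega,\sim)$ and may change from line to line.

\begin{theorem}
\label{Thm:Spin}
Suppose that an admissible pattern exists. If $0<\beta\leq1$ and $\beta d\geq C\log n$, then
$$
\sum_{s\text{ not a ground state}}e^{-\beta e(s)}\leq\frac{C}{\beta d}\,D^{n/2}.
$$
\end{theorem}

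The proof is given after Lemma \ref{Lemma:Small}, and the hypotheses of the theorem are in force until then. Put $Z=\sum_se^{-\beta e(s)}$, and let $s$ be a random configuration with law $e^{-\beta e(s)}/Z$.

For a vertex $v$, let $\calN(v)$ be its set of neighbours, and let $\nu_v$ be the empirical distribution of $(s_u)_{u\in\calN(v)}$. Define
$$
n_v(a)=|\{u\in\calN(v):s_u\not\sim a\}|,\qquad z_v=\sum_{a\in\Omega}e^{-\beta n_v(a)/8}.
$$
We call $v$ \emph{good} if there is a dominant pattern $(L_v,W_v)$ such that every element of $W_v$ occurs at least $d/(2q)$ times on $\calN(v)$, and the number $j_v$ of neighbours $u$ with $s_u\notin W_v$ is at most $1/\beta$. Otherwise, $v$ is \emph{bad}. We may assume that $1/\beta+1<d/(2q)$, so the pattern of a good vertex is unique. These notions depend only on the restriction of $s$ to $\calN(v)$. For a good vertex $v$, dominance gives
\begin{equation}
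\label{Eqn:Good}
n_v(a)\geq\frac d{2q}\ \text{ for }a\notin L_v,\qquad
n_v(a)\leq\frac1\beta\ \text{ for }a\in L_v,\qquad
\sum_{a\in L_v}n_v(a)\geq j_v.
\end{equation}

An edge $uv$ is \emph{consistent} if $u,v$ are good and $L_u=W_v$, or equivalently $L_v=W_u$. The other edges are \emph{defective}. With $w$ as in Lemma \ref{Lemma:Covering}, set
$$
B=|\{v:v\text{ is bad}\}|,\qquad J=\sum_{v\text{ good}}j_v,\qquad M=\sum_{e\text{ defective}}w(e).
$$
Put $f(v)=\log(|L_v|/|W_v|)$ if $v$ is good, and $f(v)=0$ if $v$ is bad.

We give a \emph{label} to each vertex $x$ of $\Gamma^+$. Suppose $x$ lies over $v$. If $v$ is bad, the label is the symbol $*$. If $v$ is good, it is $(L_v,W_v)$ for $x\in V_0$ and $(W_v,L_v)$ for $x\in V_1$. An edge of $\Gamma^+$ is called defective if it lies over a defective edge. The two ends of any other edge have the same label.

Shannon entropy is denoted by $\ent$. We use Gibbs' inequality $\ent(Y)\leq\bbE\log(1/\pi(Y))$, valid for any measure $\pi$ of total mass at most one. If $Y$ takes at most $k$ values other than $y_0$, we may give mass $1-1/n$ to $y_0$ and mass $1/(kn)$ to each other value, and obtain
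\begin{equation}
\label{Eqn:Fano}
\ent(Y)\leq\bbP(Y\neq y_0)\log(kn)+\frac2n.
\end{equation}

\subsection{Bounding the number of defects}

\begin{lemma}
\label{Lemma:Local}
If $v$ is good, then
$$
\log z_v\leq\log|L_v|-\frac{\beta j_v}{16q}+qe^{-\beta d/(16q)}.
$$
If $v$ is bad, then $\ent(\nu_v)+\log z_v\leq\log D-c$.
\end{lemma}

\begin{proof}
For a good vertex, \eqref{Eqn:Good} and the inequality $e^{-t}\leq1-t/2$ on $[0,1]$ give
$$
z_v\leq|L_v|-\beta j_v/16+qe^{-\beta d/(16q)}.
$$
The first bound follows from $\log z_v\leq\log|L_v|+(z_v-|L_v|)/|L_v|$.

Suppose no choice of constants gives the second bound. Then there is a sequence of bad vertices, with $\beta d\to\infty$, along which $\ent(\nu_v)+\log z_v\geq\log D-o(1)$. Passing to a subsequence, we may assume that $\nu_v\to\nu$ and that $e^{-\beta n_v(a)/8}\to t_a\in[0,1]$ for every $a$. Let $W$ be the support of $\nu$ and let $L=\{a:t_a>0\}$. If $a$ is incompatible with some $b\in W$, then $\beta n_v(a)\geq\beta d\,\nu_v(b)\to\infty$. Hence $(L,W)$ is a pattern, and
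$$
\log D\leq\ent(\nu)+\log\sum_at_a\leq\log|W|+\log|L|\leq\log D.
$$
Therefore $(L,W)$ is dominant, $\nu$ is uniform on $W$, and $t_a=1$ for $a\in L$. The number of neighbours with values outside $W$ is at most $\sum_{a\in L}n_v(a)=o(1/\beta)$. So the vertices are eventually good, which is a contradiction.
\end{proof}

The next lemma detects defective edges between good vertices. It is needed because the weight $w$ may be concentrated on very few edges at each vertex.

\begin{lemma}
\label{Lemma:Edges}
We have
$$
\bbE\sum_vf(v)\leq C\,\bbE(B+J)-\frac2q\,\bbE M.
$$
\end{lemma}

\begin{proof}
For good $u,v$, the inclusion $L_u\subseteq W_v$ says that $(L_u,L_v)$ is a pattern, so it is symmetric in $u,v$. Write $M=M_1+M_2+M_3$. Here $M_1$ is the weight of the edges with a bad end, and $M_2$ (resp.\ $M_3$) is the weight of the edges $uv$ with good ends and $L_u\not\subseteq W_v$ (resp.\ $L_u\subsetneq W_v$). Clearly $M_1\leq B$.

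For good $u,v$, we have $f(u)+f(v)=2\log(|L_u|/|W_v|)$. This vanishes on consistent edges, and is at most $-2/q$ on the edges counted by $M_3$. Since $|f|\leq\log q$ and the vertex sums of $w$ equal one,
$$
\sum_vf(v)=\sum_{uv\in E}w(uv)(f(u)+f(v))\leq C(M_1+M_2)-\frac2qM.
$$

It remains to bound $\bbE M_2$. Fix adjacent vertices $u,v$, and consider a configuration in which both are good and $L_u\not\subseteq W_v$. Change $s_u$ to an element $a$ of $L_u\setminus W_v$. By \eqref{Eqn:Good}, the probability of the configuration is multiplied by at least $e^{-1}$. At most $q$ configurations have the same image. After the change, $a$ occurs at most $1/\beta+1<d/(2q)$ times on $\calN(v)$. Thus in the new configuration, either $v$ is bad, or $v$ is good and $s_u\notin W_v$. It follows that
$$
\bbP(u,v\text{ good},\ L_u\not\subseteq W_v)\leq 3q\bigl(\bbP(v\text{ bad})+\bbP(v\text{ good},\ s_u\notin W_v)\bigr).
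$$
Multiplying by $w(uv)$ and summing over the pairs $(u,v)$ gives $\bbE M_2\leq C\,\bbE(B+J)$.
\end{proof}

\begin{lemma}
\label{Lemma:Entropy}
The inequalities $Z\leq CD^{n/2}$ and $\bbE(B+J+M)\leq C/\beta$ hold.
\end{lemma}

\begin{proof}
Let $\gamma=c_0\beta$ and $\alpha=\frac12-\gamma$, where $c_0\in(0,\frac14]$ will be chosen at the end. Let $R\subseteq V$ contain each vertex independently with probability $\alpha$. Let $\Theta=(T,(P_x))$ be as in Lemma \ref{Lemma:Covering}. We take $s,R,\Theta$ to be independent. Let $\Sigma$ consist of $\Theta$ together with the labels of the vertices of $T$. By the chain rule,
\begin{equation}
\label{Eqn:Chain}
\begin{split}
\log Z&=\ent(s)-\beta\,\bbE e(s)\\
&\leq\ent(\Sigma\mid\Theta)+\ent(s_R\mid\Sigma,R)+\bigl(\ent(s_{V\setminus R}\mid s_R,R)-\beta\,\bbE e(s)\bigr).
\end{split}
\end{equation}
We estimate the three terms in turn.

Since $T$ is connected, its labels are determined by the label of one vertex, the set of defective edges of $T$, and the labels at the ends of those edges. For each edge of $T$, apply \eqref{Eqn:Fano} to the variable which records the two labels if the edge is defective, and takes a default value otherwise. Using \eqref{Eqn:Load}, we get
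\begin{equation}
\label{Eqn:First}
\ent(\Sigma\mid\Theta)\leq C+\frac{C\log n}d\,\bbE M.
\end{equation}

For the second term, put $\tau_v=W_v$ if $v$ is good, and $\tau_v=*$ if $v$ is bad. The label of a lift $x$ of $v$ determines $\tau_v$. Unless $P_x$ has a defective edge, this label equals the label at the other end of $P_x$, which is recorded in $\Sigma$. So \eqref{Eqn:Fano}, applied conditionally on $\Sigma$, and \eqref{Eqn:Load} yield
$$
\sum_v\ent(\tau_v\mid\Sigma)\leq2+C\log n\;\bbE M.
$$
Every element of $R$ lies in exactly $d$ of the sets $\calN(v)\cap R$. By Shearer's inequality \cite{CGFS},
$$
\ent(s_R\mid\Sigma,R)\leq\frac1d\sum_v\bigl(\ent(\tau_v\mid\Sigma)+\ent(s_{\calN(v)\cap R}\mid\tau_v,R)\bigr).
$$
Given $\tau_v=W$, we apply Gibbs' inequality with the product of the measures giving mass $(1-1/n)/|W|$ to each element of $W$ and mass $1/(qn)$ to each other element. Given $\tau_v=*$, we first reveal $\nu_v$, which has at most $n^q$ possible values, and then use the product of copies of $\nu_v$. Put $h_v=\log|W_v|$ for good $v$, and $h_v=\ent(\nu_v)$ for bad $v$. As $R$ is independent of $s$, we obtain
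$$
\ent(s_{\calN(v)\cap R}\mid\tau_v,R)\leq\alpha d\,\bbE h_v+\frac{2d}n+C\log n\;\bbE\bigl(1_{v\text{ bad}}+j_v1_{v\text{ good}}\bigr).
$$
Consequently,
\begin{equation}
\label{Eqn:Second}
\ent(s_R\mid\Sigma,R)\leq\alpha\sum_v\bbE h_v+C+\frac{C\log n}d\,\bbE(B+J+M).
\end{equation}

For the third term, let $n_v^R(a)$ count the vertices $u\in\calN(v)\cap R$ with $s_u\not\sim a$. Then $e(s)\geq\sum_{v\notin R}n^R_v(s_v)$. We use subadditivity of entropy over $v\notin R$, followed by Gibbs' inequality for the probability measure proportional to $e^{-\beta n_v^R(a)}$. This bounds the third term by
$$
\bbE\sum_{v\notin R}\log\sum_ae^{-\beta n_v^R(a)}.
$$
Given $s$ and the event $v\notin R$, the mean of $e^{-\beta n_v^R(a)}$ is $(1-\alpha+\alpha e^{-\beta})^{n_v(a)}$. This is at most $e^{-\beta n_v(a)/8}$, because $\alpha\geq\frac14$ and $\beta\leq1$. By Jensen's inequality,
\begin{equation}
\label{Eqn:Third}
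\ent(s_{V\setminus R}\mid s_R,R)-\beta\,\bbE e(s)\leq(1-\alpha)\sum_v\bbE\log z_v.
\end{equation}

We now apply Lemma \ref{Lemma:Local}. For a good vertex, it gives
$$
\alpha h_v+(1-\alpha)\log z_v\leq\frac12\log D+\gamma f(v)-c\beta j_v+\frac1n.
$$
For a bad vertex, since $z_v\leq q$, it gives
$$
\alpha h_v+(1-\alpha)\log z_v=\alpha(h_v+\log z_v)+2\gamma\log z_v\leq\frac12\log D-c
$$
if $c_0$ is small. Substitute \eqref{Eqn:First}, \eqref{Eqn:Second}, \eqref{Eqn:Third} and these two bounds in \eqref{Eqn:Chain}, and use Lemma \ref{Lemma:Edges}. With constants that do not depend on $c_0$, we find
$$
\log\frac Z{D^{n/2}}\leq C+\frac{C\log n}d\,\bbE(B+J+M)-(c-Cc_0)\beta\,\bbE(B+J)-\frac{2c_0\beta}q\,\bbE M.
$$
Fix $c_0$ so that $Cc_0\leq c/2$. If $\beta d/\log n$ is large enough, the term containing $\log n$ is absorbed, and
$$
\log\frac Z{D^{n/2}}\leq C-c\beta\,\bbE(B+J+M).
$$
The left side is non-negative since an admissible pattern exists. Both claims follow.
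\end{proof}

\subsection{Bounding the weight of small perturbations}

Fix an admissible pattern. Let $\Lambda_v$ be the set of values allowed at $v$ in its ground states, and put $X(s)=\{v:s_v\notin\Lambda_v\}$.

\begin{lemma}
\label{Lemma:Small}
There is a constant $\eta\in(0,\frac14]$, depending only on $q$, such that
$$
\sum_{s\,:\,1\leq|X(s)|\leq\eta d}e^{-\beta e(s)}\leq e^{-c\beta d}D^{n/2}.
$$
\end{lemma}

\begin{proof}
Let $m=\lfloor1/\beta\rfloor$, so that $m\geq1/(2\beta)$. Given a set $X'$, write $m_u=|\calN(u)\cap X'|$, and call $u$ \emph{saturated} if $m_u\geq m$.

Fix a set $X$ with $1\leq|X|\leq\eta d$. Starting from $X'=\emptyset$, keep adding to $X'$ a vertex of $X\setminus X'$ with at least $d/2$ unsaturated neighbours, for as long as one exists. Let $k\geq1$ be the final size of $X'$. Each addition increases $\sum_{u\notin X}\min\{m,m_u\}$ by at least $d/2-|X|\geq d/4$. Hence
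$$
\sum_{u\notin X}\min\{1,\beta m_u\}\geq\frac{\beta dk}4.
$$

Fix also the values $s_v\notin\Lambda_v$ for $v\in X$, and let $u\notin X$. By dominance, the value at each neighbour of $u$ in $X'$ is incompatible with some element of $\Lambda_u$. So one element of $\Lambda_u$ is incompatible with the values at $m_u/q$ or more of these neighbours. Keeping only the edges between $X'$ and $V\setminus X$, we see that the configurations with the given $X$ and $s_X$ have total weight at most
$$
\prod_{u\notin X}\bigl(|\Lambda_u|-1+e^{-\beta m_u/q}\bigr)
\leq D^{n/2}\prod_{u\notin X}\exp\Bigl(-\frac{\min\{1,\beta m_u\}}{2q^2}\Bigr)
\leq D^{n/2}e^{-\beta dk/(8q^2)}.
$$

We count the pairs $(X,s_X)$ with a given $k$. There are at most $(qn)^k$ choices for $X'$ and its values. The set $X'$ determines the saturated vertices, and there are at most $dk/m\leq2\beta dk$ of them. Let $Y$ be the set of vertices with more than $d/2$ saturated neighbours, and put $y=4\beta dk$. Then $|Y|\leq y$ and $X\setminus X'\subseteq Y$. If $Y$ is nonempty, then $d/2<2\beta dk$, so that $|X|\leq\eta y$. In either case, the number of choices for $X\setminus X'$ and its values is at most
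$$
\sum_{i\leq\eta y}\binom{|Y|}iq^i\leq\eta^{-\eta y}(1+q\eta)^y.
$$
For small $\eta$, this is at most $e^{\beta dk/(16q^2)}$. The sum in the lemma is therefore at most $D^{n/2}\sum_{k\geq1}(qn\,e^{-\beta d/(16q^2)})^k$, and the claim follows from $\beta d\geq C\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Spin}]
Take $(T,(P_x))$ independent of $s$. We claim that the following statements hold together with probability at least $1-C/(\beta d)$.
\begin{enumerate}
\item No edge of $T$ is defective.
\item At most $\eta d/3$ of the paths $P_x$ have a defective edge.
\item At most $\eta d/3$ vertices of $\Gamma$ are bad.
\item Every good vertex $v$ satisfies $s_v\in L_v$.
\end{enumerate}
The first three follow from Lemma \ref{Lemma:Entropy}, \eqref{Eqn:Load} and Markov's inequality. For the last one, condition on the values of $s$ away from $v$. If $v$ is good, then by \eqref{Eqn:Good} the conditional probability of $s_v\notin L_v$ is at most $qe^{1-\beta d/(2q)}$. A union bound over $v$ proves the claim.

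Suppose the four statements hold. By (1) and (2), all but at most $\eta d/3$ vertices of $\Gamma^+$ carry the same label. Since $\Gamma^+$ has at least $2d$ vertices, (3) shows that this label is a dominant pattern $(L,W)$. If $\Gamma$ is non-bipartite, then both lifts of some vertex carry this label, which forces $L=W$. So the pattern is admissible, and by (4) it satisfies $|X(s)|\leq\eta d$.

Thus the configurations with $|X(s)|>\eta d$ for every admissible pattern have total weight at most $CZ/(\beta d)\leq CD^{n/2}/(\beta d)$. Every other configuration which is not a ground state is counted by Lemma \ref{Lemma:Small} for one of the boundedly many admissible patterns.
\end{proof}

The proof of Lemma \ref{Lemma:Entropy} builds on the entropy method of Kahn \cite{Kahn} and of Galvin and Tetali \cite{GalvinTetali}. This method was used to show that a single dominant pattern prevails on tori and lattices by Engbers and Galvin \cite{EngbersGalvin} and by Peled and Spinka \cite{PeledSpinka}. To our knowledge, the idea of revealing the local patterns on a sparse connected set is due to Hadas and Spinka \cite{HadasSpinka}, who used it for the hard-core model on bipartite graphs. The count in Lemma \ref{Lemma:Small} is in the style of Sapozhenko \cite{Sapozhenko}.

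\section{The rank of the adjacency matrix}

Fix a prime $\ell$. In this section, constants may depend on $\ell$. Let $(a_e)_{e\in E}$ be independent integer-valued random variables, and suppose that
$$
\bbP(a_e\equiv r\bmod\ell)\leq1-\rho\qquad\text{for all }e\in E,\ r\in\bbZ.
$$
Let $A$ be the symmetric $V\times V$ matrix with entry $a_{uv}$ at each edge $uv$, and zeros elsewhere.

\begin{theorem}
\label{Thm:Rank}
If $\rho d\geq C\log n$, then $\bbP(\det A=0)\leq C(\rho d)^{-1/5}$.
\end{theorem}

Theorem \ref{Thm:Main} is the case of Bernoulli entries with $\ell=2$. Corollary \ref{Cor:Band} is obtained with $\ell=3$ and $\rho=\frac12$. We need two lemmas, in which $\rho d\geq C\log n$ is assumed.

For $v\in V$, let $V(v)$ be the side containing $\calN(v)$ if $\Gamma$ is bipartite, and let $V(v)=V$ otherwise. A vector $x\in\bbF_\ell^V$ is \emph{thin at $v$} if it does not vanish identically on $V(v)$, but has fewer than $d/4$ nonzero entries on $\calN(v)$.

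\begin{lemma}
\label{Lemma:Kernel}
Let $I\subseteq V$ and $v\in V$.
\begin{enumerate}
\item With probability at least $1-C\ell^{|I|}/(\rho d)$, no vector $x\in\bbF_\ell^V$ for which $Ax$ vanishes outside $I$ is thin at $v$.
\item Assume that $I$ meets the two sides equally if $\Gamma$ is bipartite. Then the kernel over $\bbF_\ell$ of the principal submatrix of $A$ on $V\setminus I$ has expected size at most $C+C\ell^{|I|}/(\rho d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Omega=\bbF_\ell^2$, and declare $(x,y)\sim(x',y')$ if $xy'+x'y=0$. This bilinear form is nondegenerate, and the spans of the two sets in a pattern are orthogonal. Hence $D=\ell^2$, and the dominant patterns are the pairs $(W^\perp,W)$ with $W$ a subspace. The subspace $\bbF_\ell\times\{0\}$ gives an admissible pattern.

Let $\zeta=e^{2\pi i/\ell}$ and $\beta=\rho/\ell^2$. An independent copy of $a_e$ differs from $a_e$ modulo $\ell$ with probability at least $\rho$. So for nonzero $t\in\bbF_\ell$, we have
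$$
|\bbE\zeta^{ta_e}|^2\leq1-\rho(1-\cos(2\pi/\ell))\leq e^{-2\beta}.
$$
For $x\in\bbF_\ell^V$, Fourier inversion gives
\begin{align*}
\bbP(Ax\text{ vanishes outside }I)
&=\ell^{|I|-n}\sum_{y\in\bbF_\ell^V,\ y_I=0}\ \prod_{uv\in E}\bbE\zeta^{a_{uv}(x_uy_v+x_vy_u)}\\
&\leq\ell^{|I|-n}\sum_{y\in\bbF_\ell^V,\ y_I=0}e^{-\beta e(s)},
\end{align*}
where $s_u=(x_u,y_u)$. We sum this over the relevant vectors $x$. By Theorem \ref{Thm:Spin}, the configurations which are not ground states contribute at most $C\ell^{|I|}/(\rho d)$ in total.

In a uniformly random ground state of a given pattern, the entries of $x$ on $V(v)$ are either all zero, or independent and uniform. By Hoeffding's inequality, $x$ is thin at $v$ with probability at most $e^{-d/8}$. So the ground states contribute at most $C\ell^{|I|}e^{-d/8}$ to the sum over thin vectors, which proves (1). For (2), we sum over the vectors with $x_I=0$, and note that each pattern has $\ell^{n-|I|}$ ground states vanishing on $I$.
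\end{proof}

\begin{lemma}
\label{Lemma:LO}
Let $\xi=(\xi_i)$ be a vector of at most $d$ independent integer-valued random variables, none of which takes any value with probability more than $1-\rho$.
\begin{enumerate}
\item If at least $m$ of the real numbers $x_i$ are nonzero, then $\bbP(\sum x_i\xi_i=t)\leq C(\rho m)^{-1/2}$ for every $t$.
\item If a real symmetric matrix $(b_{ij})$ has at least $d^2/10$ nonzero off-diagonal entries, then $\bbP(\sum b_{ij}\xi_i\xi_j=0)\leq C(\rho d)^{-1/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Kolmogorov--Rogozin inequality \cite{Rogozin}. For (2), a random partition shows that the indices can be split into two sets $I_1,I_2$ such that at least $d^2/40$ nonzero entries lie in $I_1\times I_2$. Then at least $d/80$ indices $j\in I_2$ have $b_{ij}\neq0$ for at least $d/80$ indices $i\in I_1$. Call these indices $j$ \emph{rich}.

Write the quadratic form as $\Phi(\xi^{(1)},\xi^{(2)})$ according to this partition, and let $\xi'$ be an independent copy of $\xi^{(1)}$. By the Cauchy--Schwarz inequality,
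$$
\bbP(\Phi(\xi^{(1)},\xi^{(2)})=0)^2\leq\bbP\bigl(\Phi(\xi^{(1)},\xi^{(2)})-\Phi(\xi',\xi^{(2)})=0\bigr).
$$
The difference is an affine function of $\xi^{(2)}$, in which $\xi_j$ has coefficient $2\sum_{i\in I_1}b_{ij}(\xi_i-\xi_i')$. For rich $j$, this coefficient vanishes with probability at most $C(\rho d)^{-1/2}$, by (1). By Markov's inequality, at least $d/160$ coefficients are nonzero with probability at least $1-C(\rho d)^{-1/2}$. Applying (1) to $\xi^{(2)}$ bounds the right side by $C(\rho d)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Rank}]
Let $k$ be the even integer with $\ell^k\leq(\rho d)^{1/2}<\ell^{k+2}$. Since $\rho d$ is large, $2\leq k\leq d/4$. Choose a set $I=\{v_1,\ldots,v_k\}$ of $k$ vertices, taken alternately from the two sides if $\Gamma$ is bipartite. Let $A_i$ be the principal submatrix of $A$ on $U_i=(V\setminus I)\cup\{v_1,\ldots,v_i\}$, and let $r_i$ be its nullity over $\mathbb{Q}$. The nullity over $\bbF_\ell$ is at least $r_i$, so Lemma \ref{Lemma:Kernel}(2) gives
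\begin{equation}
\label{Eqn:Start}
\bbP(r_0\geq k)\leq C\ell^{-k}\leq C(\rho d)^{-1/2}.
\end{equation}
Let $\xi=(a_{uv_i})_{u\in\calN(v_i)\cap U_{i-1}}$, which is independent of $A_{i-1}$. We claim that for each $i$, the following two implications hold with probability at least $1-C(\rho d)^{-1/4}$.
\begin{enumerate}
\item[(a)] If $A_{i-1}$ has a nonzero rational kernel vector supported in $V(v_i)$, then $r_i=r_{i-1}-1$.
\item[(b)] If $\Gamma$ is non-bipartite and $r_{i-1}=0$, then $r_i=0$.
\end{enumerate}

For (a), choose such a vector $x$ as a function of $A_{i-1}$, with coprime integer entries, and extend it by zero. Its reduction modulo $\ell$ is nonzero on $V(v_i)$, and $Ax$ vanishes outside $I$. By Lemma \ref{Lemma:Kernel}(1), the probability that $x$ exists and has fewer than $d/4$ nonzero entries on $\calN(v_i)$ is at most $C(\rho d)^{-1/2}$. Given any $A_{i-1}$ for which $x$ has at least $d/4$ such entries, Lemma \ref{Lemma:LO}(1) shows that $\sum_ux_u\xi_u\neq0$ with probability at least $1-C(\rho d)^{-1/2}$. In that case, the new column lies outside the column space of $A_{i-1}$. By symmetry of the matrix, the rank increases by two.

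For (b), let $u\in\calN(v_i)\cap U_{i-1}$. Scale the column of $A_{i-1}^{-1}$ indexed by $u$ to have coprime integer entries, and extend it by zero. This gives a vector $x$, nonzero modulo $\ell$, such that $Ax$ vanishes outside $I\cup\{u\}$. By Lemma \ref{Lemma:Kernel}(1), the probability that $A_{i-1}$ is invertible and this column has fewer than $d/4$ nonzero entries on $\calN(v_i)$ is at most $C(\rho d)^{-1/2}$. By Markov's inequality, outside an event of probability $C(\rho d)^{-1/2}$, this happens for at most $d/4$ vertices $u$. Then the restriction $b$ of $A_{i-1}^{-1}$ to $\calN(v_i)\cap U_{i-1}$ has at least $\frac d2\cdot\frac d4-d\geq d^2/10$ nonzero off-diagonal entries. Since
$$
\det A_i=-\det A_{i-1}\sum_{u,u'}b_{uu'}\xi_u\xi_{u'},
$$
the claim follows from Lemma \ref{Lemma:LO}(2), applied conditionally on $A_{i-1}$.

Suppose now that $r_0<k$ and that (a), (b) hold for all $i$. If $\Gamma$ is non-bipartite, then $r_i=\max\{r_{i-1}-1,0\}$, and hence $r_k=0$.

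Let $\Gamma$ be bipartite, and let $i$ be odd. The set $U_{i-1}$ meets the two sides equally, so the kernel of $A_{i-1}$ is the direct sum of two subspaces of equal dimension, one supported on each side. If $r_{i-1}>0$, then (a) gives $r_i=r_{i-1}-1$. If $r_{i-1}=0$, then $r_i\leq1$. The set $U_i$ has more vertices on the side of $v_i$, which is $V(v_{i+1})$, so $A_i$ has a nonzero kernel vector supported there. By (a), $r_{i+1}=r_i-1$. Thus $r_{i+1}=\max\{r_{i-1}-2,0\}$, and again $r_k=0$.

As $A_k=A$, the claim and \eqref{Eqn:Start} give $\bbP(\det A=0)\leq Ck(\rho d)^{-1/4}\leq C(\rho d)^{-1/5}$.
\end{proof}

Exposing the vertices one at a time, and the decoupling in Lemma \ref{Lemma:LO}(2), are techniques of Costello, Tao and Vu \cite{CTV}.

\section{The sandpile group}
\label{Sec:Sandpile}

We use the moment method of Wood. Let $\Sur(X,G)$ denote the set of surjective homomorphisms from $X$ to $G$. By \cite[Theorem 8.3]{Wood}, the following holds for any positive integer $a$. Let $X_n,Y_n$ be random finitely generated abelian groups such that $\bbE|\Sur(X_n,G)|$ and $\bbE|\Sur(Y_n,G)|$ both tend to $|\wedge^2G|$ for every finite abelian group $G$ of exponent dividing $a$. Then for every such $G$, the probabilities of $X_n\otimes\bbZ/a\bbZ\simeq G$ and $Y_n\otimes\bbZ/a\bbZ\simeq G$ tend to the same limit. By \cite[Theorems 1.1, 1.2]{Wood}, the sandpile groups of the random graphs $G(n,\frac12)$ have these limiting moments, and their Sylow subgroups have the limiting law stated in Theorem \ref{Thm:Sandpile}.

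Fix a nontrivial finite abelian group $G$, with character group $\widehat G$. Let $\Omega=G\times\widehat G$, written additively, and put $Q(g,\chi)=\chi(g)$. Then $Q(-z)=Q(z)$, and
$$
\langle z,z'\rangle=\frac{Q(z+z')}{Q(z)Q(z')}
$$
is a perfect symmetric pairing on $\Omega$. Declare $z\sim z'$ if $Q(z-z')=1$. A subgroup $W$ of $\Omega$ is called \emph{Lagrangian} if $|W|=|G|$ and $Q=1$ on $W$.

\begin{lemma}
\label{Lemma:Lagrangian}
We have $D=|G|^2$. The dominant patterns of the form $(L,L)$ are those in which $L$ is a coset of a Lagrangian subgroup. If $|G|$ is odd, there are no other dominant patterns.
\end{lemma}

\begin{proof}
Let $(L,L')$ be a pattern with $L,L'$ nonempty. For $a,a'\in L$ and $b,b'\in L'$, we have
$$
\langle a-a',b-b'\rangle=\frac{Q(a-b')Q(a'-b)}{Q(a-b)Q(a'-b')}=1.
$$
So if $W$ is the subgroup generated by $L-L$, then $L\subseteq a+W$ and $L'\subseteq b+W^\perp$. Hence $|L||L'|\leq|G|^2$. Equality holds when $L=L'$ is a coset of a Lagrangian subgroup, such as $G\times\{1\}$.

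For a dominant pattern, both inclusions are equalities. If $L=L'$, it follows that $W$ is Lagrangian. In general, $Q=1$ on the coset $z+U$, where $z=a-b$ and $U=W+W^\perp$. For $u,u'\in U$, this gives
$$
\langle u,u'\rangle=\frac{Q(z+u+u')Q(z)}{Q(z+u)Q(z+u')}=1.
$$
Thus $U\subseteq U^\perp=W\cap W^\perp$, that is, $W=W^\perp$. For $u\in W$, we have $Q(u)^2=\langle u,u\rangle=1$. If $|G|$ is odd, this forces $Q(u)=1$, and then $\langle z,u\rangle=1$. So $z\in W$, and $L=L'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Sandpile}]
Let $a$ be a power of $\ell$ larger than the exponent of $K$. The group $S(\Gamma_p)$ is finite with Sylow $\ell$-subgroup $K$ if and only if $S(\Gamma_p)\otimes\bbZ/a\bbZ\simeq K$. So it suffices to prove that $\bbE|\Sur(S(\Gamma_p),G)|\to|\wedge^2G|$ for every nontrivial finite abelian $\ell$-group $G$.

Let $\Delta$ be the Laplacian of $\Gamma_p$. The homomorphisms $S(\Gamma_p)\to G$ correspond to the maps $F:V\to G$ with $\Delta F=0$, taken up to an additive constant. Such a homomorphism is surjective exactly when the differences $F(u)-F(v)$ generate $G$, in which case we call $F$ \emph{generating}. For $\chi\in\widehat G^V$, write $s_v=(F(v),\chi_v)$. Then $\prod_v\chi_v((\Delta F)(v))$ is the product of $Q(s_u-s_v)$ over the edges $uv$ of $\Gamma_p$. By Fourier inversion,
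$$
\bbE|\Sur(S(\Gamma_p),G)|=|G|^{-n-1}\sum_{s\,:\,F\text{ generating}}\ \prod_{uv\in E}\bigl(1-p+p\,Q(s_u-s_v)\bigr).
$$
Put $\beta=\min\{p,1-p\}/|G|^2$. If $s_u\sim s_v$, the factor of the edge $uv$ is $1$. Otherwise, $Q(s_u-s_v)$ is a nontrivial $|G|$-th root of unity, and the squared modulus of the factor is at most
$$
1-2p(1-p)(1-\cos(2\pi/|G|))\leq e^{-2\beta}.
$$
Since $\beta d/\log n\to\infty$, Theorem \ref{Thm:Spin} shows that
$$
\bbE|\Sur(S(\Gamma_p),G)|=|G|^{-n-1}\,\#\{\text{ground states with }F\text{ generating}\}+o(1).
$$

By hypothesis, $|G|$ is odd or $\Gamma$ is non-bipartite. So by Lemma \ref{Lemma:Lagrangian}, the ground states are the maps from $V$ into a coset of a Lagrangian subgroup $W$. Each $W$ has $|G|$ cosets, and each coset has $|G|^n$ ground states. Two distinct cosets, of the same or of different Lagrangian subgroups, share at most $(|G|/2)^n$ ground states. If the projection $W\to G$ is not surjective, then $F$ is never generating. If it is surjective, then $F$ is generating for a proportion $1-o(1)$ of the ground states of each coset.

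The limit is therefore the number of Lagrangian subgroups which project onto $G$. These are the graphs of the homomorphisms $\varphi:G\to\widehat G$ with $\varphi(g)(g)=1$ for all $g$. They correspond to the characters of $\wedge^2G$, so their number is $|\wedge^2G|$.
\end{proof}

\end{document}
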